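\documentclass[reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[Soliton resolution for ZK equations in dimension three]{Soliton resolution for three-dimensional Zakharov-Kuznetsov equations with generic or truncated nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{propo}[lemm]{Proposition}
\newtheorem{rema}[lemm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\re}{Re}
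\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}


\begin{document}

\begin{abstract}
We prove a form of the soliton resolution conjecture for the equation $\partial_tu+\partial_x(\Delta u+f(u))=0$ in $\R^3$. It holds for a Baire-generic nonlinearity $f$ of at most quadratic growth, and for every such $f$ which vanishes near the origin. The second class contains the Zakharov-Kuznetsov equation modified only at arbitrarily small amplitudes. No assumption of size, symmetry or spectral nature is made: outside a set of times of density zero, every solution bounded in $H^1$ is the sum of a linear wave, of decoupled solitary waves, and of a remainder which tends to zero uniformly in the whole space.

The main ingredient is a Liouville property for large non-radiating solutions. It combines analytic continuation along the complex characteristic surfaces of the equation with the ergodic theorem and a Carleman estimate.
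\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Zakharov-Kuznetsov equation}
We study the long time behavior of large real-valued solutions of
\begin{equation}\label{ZK}
\partial_tu+\partial_x\left(\Delta u+f(u)\right)=0,\qquad \bx=(x,\by)=(x,y_1,y_2)\in\R^3 .
\end{equation}
For $f(u)=u^2$, this is the Zakharov-Kuznetsov (ZK) equation \cite{ZK74}, a model for ion-acoustic waves in a magnetized plasma. It is not known to be integrable. Herr and Kinoshita \cite{HK23} proved that it is globally well-posed in $H^1(\R^3)$.

We fix $K\ge2$ and let the nonlinearity vary in
\[
\cF:=\left\{f\in C^1(\R):\ f(0)=0,\ |f'(s)|\le K|s|\ \text{for all } s\in\R\right\},
\]
which is a complete metric space for $C^1$ convergence on compact sets. We call $f\in\cF$ \emph{truncated} if it vanishes in a neighborhood of $0$, and we denote by $\cF_0$ the set of such $f$. This set is dense in $\cF$: one may replace $f'(s)$ by $\chi(s/\delta)f'(s)$, where $0\le\chi\le1$ is a smooth function equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. Starting from $s^2$, this produces a nonnegative $f\in\cF_0$ for which \eqref{ZK} is exactly the ZK equation wherever $|u|>\delta$.

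A \emph{bounded solution} on an interval $I$ is a function $u\in L^\infty(I:H^1(\R^3))$ which solves \eqref{ZK} in the sense of distributions. Since $f(u)\in L^\infty(I:L^2)$, such a function is weakly continuous in $H^1$, satisfies the Duhamel formula and, by mollification, conserves the mass $M(u):=\int u^2$. Every $u_0\in H^1$ gives rise to a bounded solution on $\R$. Indeed, the equation with a frequency-truncated nonlinearity conserves mass and energy, these control the $H^1$ norm by the Gagliardo-Nirenberg inequality, and one can pass to a weak limit. Our results apply to all bounded solutions, so uniqueness will play no role.

\subsection{Solitary waves}
A \emph{solitary wave} of speed $c\ge0$ is a solution $Q(x-ct,\by)$ whose \emph{profile} $Q\in H^1(\R^3)\setminus\{0\}$ satisfies
\begin{equation}\label{eq:Q}
-\Delta Q+cQ=f(Q).
\end{equation}
For $f(s)=s^2$ and for its truncations above, profiles exist for every $c>0$ (see \cite{BL83}). Let $M_*\in[0,+\infty]$ be the infimum of the masses of all profiles. If $f\in\cF_0$, then $\|\nabla Q\|_{L^2}^2\le\int Qf(Q)\le C\min(\|Q\|_{L^3}^3,\|Q\|_{L^6}^6)$, and the Sobolev and Gagliardo-Nirenberg inequalities give $M_*>0$.

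Much is known about the ZK flow near solitary waves. Orbital stability is due to de Bouard \cite{deB96}. Asymptotic stability was obtained by C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS16} in dimension two and by Farah, Holmer, Roudenko and Yang \cite{FHRY23} in dimension three. Valet \cite{Va21} constructed multi-solitons. Pilod and Valet \cite{PV24} proved the asymptotic stability of well-ordered sums of solitary waves, by adapting the method of Martel, Merle and Tsai \cite{MMT02}, and then described the collision of two nearly equal waves \cite{PV24b}. These asymptotic stability results use a Liouville property in the sense of Martel and Merle \cite{MM01}: a solution which remains localized and close to a solitary wave is a solitary wave. In \cite{CMPS16,FHRY23}, this property is proved by linearization and depends on a numerical verification.

\subsection{Soliton resolution}
The soliton resolution conjecture predicts that solutions of any size split into solitary waves and radiation. For the three-dimensional ZK equation, it is supported by the simulations of Klein, Roudenko and Stoilov \cite{KRS21}, and it is one of the motivations of \cite{PV24}. For large data, M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP21} proved local decay in regions which contain no solitary wave.

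The conjecture is known for integrable equations such as KdV \cite{ES83}. For the energy critical wave equation, it was proved in the radial case in \cite{DKM13}, and without symmetry along a sequence of times in \cite{DJKM17}. For Schr\"odinger equations in high dimension, Tao \cite{Tao07} showed that bounded solutions split into radiation and elements of a compact attractor, which leaves the problem of identifying these elements. Komech conjectured that attraction to solitary waves holds for \emph{generic} translation-invariant Hamiltonian equations. This has been verified for a field coupled to one particle (see the survey \cite{CKK}).

Our main result establishes the resolution for generic equations of the form \eqref{ZK}, and for all truncated ones. We write $S(t):=e^{-t\partial_x\Delta}$. A measurable set $\mathcal E\subset\R_+$ has \emph{density zero} if $|\mathcal E\cap[0,T]|=o(T)$ as $T\to+\infty$.

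\begin{theo}\label{theo:main}
There exists a dense $G_\delta$ subset $\mathcal R$ of $\cF$, containing $\cF_0$, with the following property. Let $f\in\mathcal R$ and let $u$ be a bounded solution of \eqref{ZK} on $\R_+$. Then there exist $u_+\in H^1(\R^3)$ and a set $\mathcal E\subset\R_+$ of density zero such that every sequence $t_n\to+\infty$ in $\R_+\setminus\mathcal E$ has a subsequence along which the following holds. There exist $J\in\{0,1,\dots,\infty\}$, solitary wave profiles $(Q_j)_{j=1}^J$ and points $\bz_{j,n}\in\R^3$ such that:
\begin{itemize}
\item[(i)] (Decoupling) $|\bz_{i,n}-\bz_{j,n}|\to+\infty$ for $i\ne j$, and $\sum_jM(Q_j)\le M(u)-M(u_+)$;
\item[(ii)] (Resolution) for all $2<q\le\infty$,
\begin{equation}\label{eq:resolution}
\lim_{k\to J}\limsup_{n\to\infty}\Big\|u(t_n)-S(t_n)u_+-\sum_{j=1}^kQ_j(\cdot-\bz_{j,n})\Big\|_{L^q(\R^3)}=0,
\end{equation}
where one takes $k=J$ if $J$ is finite.
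\end{itemize}
In particular, $J\le M(u)/M_*<\infty$ if $f\in\cF_0$.
\end{theo}

When $f$ has the sign of the ZK nonlinearity, we obtain in addition statements in $L^2$ with no exceptional times.

\begin{theo}\label{theo:positive}
Let $f\in\cF_0$ be nonnegative, and let $u$, $u_+$ be as in Theorem \ref{theo:main}.
\begin{itemize}
\item[(i)] (Scattering behind the solitary waves) There exists $\beta>0$ such that all the $Q_j$ have speed at least $\beta$, and
\[
\lim_{t\to+\infty}\|u(t)-S(t)u_+\|_{L^2(x<\beta t)}=0 .
\]
\item[(ii)] (Complete resolution below $2M_*$) If $M(u)-M(u_+)<2M_*$, then either $u(t)-S(t)u_+\to0$ in $L^2(\R^3)$, or
\[
\lim_{t\to+\infty}\ \inf_Q\|u(t)-S(t)u_+-Q\|_{L^2(\R^3)}=0,
\]
where $Q$ runs over the (translation-invariant) set of solitary wave profiles.
\end{itemize}
\end{theo}

\begin{rema}
Theorem \ref{theo:main} requires no information on the solitary waves. They may change sign, be unstable or be degenerate. For this reason, the profiles are allowed to depend on the sequence. The proof also shows that the exceptional times are rare in every long interval, and not only in $[0,T]$ (see \eqref{eq:uniform}).
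\end{rema}

\begin{rema}
The choice of the $C^1$ topology is not essential. If $\cF'$ is a complete metric space, continuously included in $\cF$, in which the truncated nonlinearities are dense, then $\mathcal R\cap\cF'$ is a dense $G_\delta$ subset of $\cF'$. An example is the set of smooth $f\in\cF$ which vanish to infinite order at $0$, with the $C^\infty$ topology.
\end{rema}

\begin{rema}
These results fall short of the full conjecture in three ways. We do not know whether the untruncated function $s^2$ belongs to $\mathcal R$. When several solitary waves are present, we do not remove the set $\mathcal E$. In that case we also do not exclude that some mass, of vanishing amplitude, remains between the solitary waves, so that $q=2$ is missing in \eqref{eq:resolution}.
\end{rema}

\subsection{Outline of the proof}
In dimension three, the kernel of $\partial_xS(t)$ decays at an integrable rate. As in \cite{Tao07}, this allows us to extract the radiation $u_+$. It also shows that the local limits $U$ of the solution at large times are \emph{non-radiating}: they are given by the Duhamel formula both from $t=-\infty$ and from $t=+\infty$. The reduction to such limit objects is also the starting point of \cite{MM01,KK07}. We do not know that $U$ is compact modulo translations. Instead, we average over time and space, in the manner of Krylov and Bogolyubov, and obtain a translation-invariant measure on non-radiating solutions. The Liouville property, Proposition \ref{propo:liouville}, states that for $f\in\cF_0$ such a measure is carried by solitary waves. Approximate versions of this conclusion are open conditions on $f$, which yields the generic statement.

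To prove the Liouville property, we first deduce from the ergodic theorem that the source $f(U)$ is supported at distance $o(|t|)$ from a line $\bx=\bv t$. The absence of radiation then makes the Fourier transform of $U(t)$ analytic near most real frequencies. We continue it along the complex characteristic surfaces, which are irreducible except for one value of the time frequency. The use of irreducibility comes from the Rellich type theorems of H\"ormander \cite{Hor73} and of Kuchment and Vainberg \cite{KV00}. The only singularity left is a complex quadric, which encodes the tail of $U$. The residue on this quadric is an entire function of time of exponential type zero. By stationarity, its zeros have positive density if there are any, which Jensen's formula forbids (see \cite{BGLS19} for other constraints on the growth of stationary entire functions). Hence the tail of $U$ is that of a travelling wave.

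It follows, by a Paley-Wiener argument, that the difference between $U$ and its translates along the line has compact support in space. A Carleman estimate shows that this difference vanishes. Unique continuation from compact supports goes back to Bourgain \cite{Bou97}, and to Panthee \cite{Pan04} for ZK. We give a direct proof of the version needed here.

\medskip
Section \ref{Sec:prop} contains the properties of bounded and of non-radiating solutions. In Section \ref{Sec:resolution}, we deduce Theorem \ref{theo:main} from the Liouville property, which is proved in Section \ref{Sec:liouville}. Theorem \ref{theo:positive} is proved in Section \ref{Sec:positive}, and the linear estimates in Appendix \ref{app:linear}.

\subsection{Notation}
\begin{itemize}
\item We denote by $(\be_1,\be_2,\be_3)$ the canonical basis of $\R^3$. For a function $V$ on $\R\times\R^3$, we set $\theta_{s,\bz}V:=V(\cdot+s,\cdot+\bz)$.
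\item We write $\widehat g(\lambda):=\int e^{\lambda\cdot\bx}g(\bx)\,d\bx$. For $\lambda=i\zeta$ with $\zeta=(\xi,\eta)\in\R\times\R^2$, this is the Fourier transform. If $g$ has compact support, then $\widehat g$ is entire on $\C^3$.
\item For $\lambda\in\C^3$, we set $\lambda_\pm:=\lambda_2\pm i\lambda_3$, $\lambda^2:=\lambda\cdot\lambda=\lambda_1^2+\lambda_+\lambda_-$ and $p_0(\lambda):=\lambda_1\lambda^2$. Thus $S(t)$ multiplies $\widehat g$ by $e^{tp_0}$, and $\partial_x$ multiplies it by $-\lambda_1$.
\item $P_N$ and $P_{\le N}$, for dyadic $N\ge1$, are Littlewood-Paley projectors, with $P_1=P_{\le1}$.
\item $\mathcal L$ is the set of the five linear forms $x$, $x\pm y_1$, $x\pm y_2$.
\end{itemize}

\section{Decomposition and properties of a bounded solution}\label{Sec:prop}

\subsection{Properties of the linear flow}
Estimate (i) below is an endpoint version of a dispersive estimate of Linares and Saut \cite{LS09}. The lemma is proved in Appendix \ref{app:linear}.

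\begin{lemm}\label{lemm:linear}
The following estimates hold.
\begin{itemize}
\item[(i)] $\|\partial_xS(t)g\|_{L^\infty}\lesssim|t|^{-4/3}\|g\|_{L^1}$.
\item[(ii)] If $g\in H^1$, then $\|S(t)g\|_{L^3}\to0$ as $|t|\to\infty$, and $\int_\R\|S(t)g\|_{L^\infty}^4dt<\infty$.
\item[(iii)] If $\ell\in\mathcal L$, $at\ge0$ and $g\in L^2$ has compact support, then $\|e^{a\ell}S(t)g\|_{L^2}\le e^{2a^3t}\|e^{a\ell}g\|_{L^2}$.
\end{itemize}
\end{lemm}

\subsection{Extraction of the radiation}
From now on, $R\ge1$ is a fixed integer. We say that a solution is \emph{$R$-bounded} if $\|u(t)\|_{H^1}\le R$ for all $t$.

\begin{lemm}\label{lemm:decomp}
There exists $C_0=C_0(K,R)$ such that the following holds. Let $f\in\cF$ and let $u$ be an $R$-bounded solution on $\R_+$. Then $S(-t)u(t)$ has a weak limit $u_+$ in $H^1$ as $t\to+\infty$. The function $v(t):=u(t)-S(t)u_+$ satisfies
\begin{align}
&v(t)=\int_t^\infty S(t-s)\partial_xf(u(s))\,ds\quad\text{in }\mathcal S'(\R^3),\label{eq:v}\\
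&\|v\|_{C^{1/17}(\R_+\times\R^3)}\le C_0,\qquad\lim_{t\to+\infty}M(v(t))=M(u)-M(u_+).\label{eq:v_bounds}
\end{align}
Moreover, for all $t\in\R$ and $\tau>0$,
\begin{equation}\label{eq:tail}
\int_{s\ge0,\ |s-t|\ge\tau}\|S(t-s)\partial_xf(u(s))\|_{L^\infty}\,ds\le C_0\tau^{-1/3}.
\end{equation}
\end{lemm}

\begin{proof}
The implicit constants depend only on $K$ and $R$. Since $|f(u)|\le Ku^2$ and $|\nabla f(u)|\le K|u||\nabla u|$, we have
\[
\|f(u)\|_{L^1}+\|\nabla f(u)\|_{L^1}+\|\nabla f(u)\|_{L^{3/2}}\lesssim1 .
\]
Lemma \ref{lemm:linear} (i) gives \eqref{eq:tail}. Together with the Duhamel formula, this yields the existence of $u_+$ and \eqref{eq:v}. The limit in \eqref{eq:v_bounds} follows by expanding $M(S(-t)u(t)-u_+)$.

By Lemma \ref{lemm:linear} (i) and by Bernstein's inequality,
\[
\|P_NS(\tau)\partial_xf(u)\|_{L^\infty}\lesssim\min\big(N^{-1}|\tau|^{-4/3},\,N^2\big).
\]
Integrating in $\tau$, we get $\|P_Nv(t)\|_{L^\infty}\lesssim N^{-1/4}$. The equation $\partial_tv=-\partial_x\Delta v-\partial_xf(u)$ then gives $\|\nabla_{t,\bx}P_{\le N}v\|_{L^\infty}\lesssim N^4$. Thus the oscillation of $v$ at scale $h\le1$ is $O(N^{-1/4}+N^4h)$, and we choose $N\sim h^{-4/17}$.
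\end{proof}

Let $\cX$ be the set of real functions $V$ on $\R\times\R^3$ such that $\|V\|_{C^{1/17}}\le C_0$ and $\sup_t\|V(t)\|_{H^1}\le2R$. We equip it with the distance
\[
d(V,V'):=\sup_{(t,\bx)}e^{-|(t,\bx)|}\min\left(1,|V-V'|(t,\bx)\right),
\]
which defines locally uniform convergence. The space $\cX$ is compact, and the translations act continuously on it. By uniform continuity and the $L^2$ bound, every $V\in\cX$ tends to $0$ as $|\bx|\to\infty$, locally uniformly in $t$. We set $v(t):=v(0)$ for $t<0$, so that $v\in\cX$.

\subsection{Non-radiating solutions}
Let $\cA_f$ be the set of $U\in\cX$ which are $R$-bounded solutions of \eqref{ZK} on $\R$ and satisfy
\begin{equation}\label{eq:nonrad}
\|S(\tau)U(s)\|_{L^\infty}\le C_0|\tau|^{-1/3}\quad\text{for all } s\in\R,\ \tau\ne0 .
\end{equation}
These conditions pass to locally uniform limits, so $\cA_f$ is compact. It is invariant under translations and under $U\mapsto U(-t,-\bx)$. By \eqref{eq:nonrad} and the Duhamel formula, every $U\in\cA_f$ satisfies
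\begin{equation}\label{eq:two_duhamel}
U(t)=\int_t^\infty S(t-s)\partial_xf(U(s))\,ds=-\int_{-\infty}^tS(t-s)\partial_xf(U(s))\,ds\quad\text{in }\mathcal S'(\R^3).
\end{equation}

\begin{lemm}[Limit objects]\label{lemm:limit}
Let $f_n\to f$ in $\cF$. Let $u_n$ be $R$-bounded solutions on $\R_+$ with nonlinearity $f_n$, and let $u_{n,+}$, $v_n$ be given by Lemma \ref{lemm:decomp}. Let $t_n\to+\infty$ satisfy
\begin{equation}\label{eq:free_small}
\sup_{t\ge t_n/2}\left(\|S(t)u_n(0)\|_{L^3}+\|S(t)u_{n,+}\|_{L^3}\right)\to0 .
\end{equation}
Then, for any $\bz_n\in\R^3$, every limit point of $\theta_{t_n,\bz_n}v_n$ belongs to $\cA_f$.
\end{lemm}

For a fixed solution, \eqref{eq:free_small} always holds, by Lemma \ref{lemm:linear} (ii).

\begin{proof}
Assume that $\theta_{t_n,\bz_n}v_n\to U$. By \eqref{eq:free_small}, $\theta_{t_n,\bz_n}u_n(t)\to U(t)$ in $L^3_{loc}$, locally uniformly in $t$, and hence weakly in $H^1$. Thus $U$ is an $R$-bounded solution with nonlinearity $f$. Fix $s\in\R$ and $\tau>0$. By \eqref{eq:tail}, the Duhamel formula and \eqref{eq:v}, the functions
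\[
S(\tau)u_n(t_n+s)-S(t_n+s+\tau)u_n(0),\qquad S(-\tau)u_n(t_n+s)-S(t_n+s-\tau)u_{n,+}
\]
are bounded by $C_0\tau^{-1/3}$ in $L^\infty$. Translating by $\bz_n$ and passing to the weak limit gives \eqref{eq:nonrad}.
\end{proof}

\begin{lemm}[Propagation of the source]\label{lemm:step}
Assume that $f=0$ on $[-2\delta,2\delta]$, where $\delta>0$. There exists an integer $k\ge1$ such that, for every $U\in\cA_f$ with $|U(0,0)|\ge\delta$ and for each sign, there is a point $(t,\bx)$ with
\[
1/k\le\pm t\le k,\qquad|\bx|\le k,\qquad|U(t,\bx)|>2\delta .
\]
\end{lemm}

\begin{proof}
By \eqref{eq:two_duhamel}, $f(U)$ does not vanish identically in $\{\pm t>0\}$. Hence each such $U$ satisfies the conclusion for some $k$. The conclusion defines an open subset of $\cX$ which increases with $k$, and $\{U\in\cA_f:|U(0,0)|\ge\delta\}$ is compact.
\end{proof}

\section{Soliton resolution}\label{Sec:resolution}

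\subsection{Proof of Theorem \ref{theo:main}}
Let $\cT$ be the compact set of the elements of $\cX$ of the form $Q(x-ct,\by)$ with $0\le c\le KC_0$. It contains $0$ and does not depend on $f$. The nonzero elements of $\cA_f\cap\cT$ are solitary waves. Conversely, a solitary wave in $\cA_f$ belongs to $\cT$, since \eqref{eq:Q} gives $c\int Q^2\le K\|Q\|_{L^\infty}\int Q^2$. For an $R$-bounded solution on $\R_+$, we set
\[
D(t):=\sup_{\bz\in\R^3}d(\theta_{t,\bz}v,\cT)\in[0,1].
\]
This function is uniformly continuous. The theorem follows from the next result.

\begin{propo}\label{propo:average}
Let $f\in\cF_0$ and $\varepsilon>0$. There exist $L>0$ and an open neighborhood $\mathcal V(f,R,\varepsilon)$ of $f$ in $\cF$ such that every $R$-bounded solution on $\R_+$ with nonlinearity in $\mathcal V(f,R,\varepsilon)$ satisfies
\[
\limsup_{T\to+\infty}\frac1L\int_T^{T+L}D(t)\,dt\le\varepsilon .
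\]
\end{propo}

\begin{proof}[Proof of Theorem \ref{theo:main} assuming Proposition \ref{propo:average}]
The set
\[
\mathcal R:=\bigcap_{R,m\ge1}\ \bigcup_{f\in\cF_0}\mathcal V(f,R,1/m),
\]
where $R$ and $m$ are integers, is a $G_\delta$ set. It is dense because it contains $\cF_0$. Let $f\in\mathcal R$ and let $u$ be $R$-bounded. Cutting a long interval into intervals of the length given by Proposition \ref{propo:average}, we find
\begin{equation}\label{eq:uniform}
\lim_{L\to+\infty}\ \sup_{T\ge0}\frac1L\int_T^{T+L}D(t)\,dt=0 .
\end{equation}
By the Koopman-von Neumann lemma, there is a set $\mathcal E$ of density zero such that $D(t)\to0$ as $t\to+\infty$ outside $\mathcal E$. Let $t_n\to+\infty$ with $t_n\notin\mathcal E$. By Lemma \ref{lemm:limit}, for any $\bz_n$, the limit points of $\theta_{t_n,\bz_n}v$ lie in $\cA_f\cap\cT$. Hence every locally uniform limit of translates of $v(t_n)$ is zero or a solitary wave profile.

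We extract the profiles by induction, passing to subsequences. Assume that $v(t_n,\cdot+\bz_{j,n})\to Q_j$ locally uniformly for $j\le k$, and that the points $\bz_{j,n}$ move away from each other. Let
\[
r_{k,n}:=v(t_n)-\sum_{j\le k}Q_j(\cdot-\bz_{j,n}),\qquad\varepsilon_k:=\lim_n\|r_{k,n}\|_{L^\infty}.
\]
If $\varepsilon_k=0$, we stop and set $J=k$. Otherwise, we choose $\bz_{k+1,n}$ such that $|r_{k,n}(\bz_{k+1,n})|\ge\varepsilon_k/2$. Since $r_{k,n}(\cdot+\bz_{j,n})\to0$ locally uniformly for $j\le k$, we have $|\bz_{k+1,n}-\bz_{j,n}|\to\infty$. Thus $v(t_n,\cdot+\bz_{k+1,n})$ converges to a profile $Q_{k+1}$ with $|Q_{k+1}(0)|\ge\varepsilon_k/2$. If the process does not stop, we take a diagonal subsequence.

Integrating over large disjoint balls and using \eqref{eq:v_bounds}, we obtain (i). If $J=\infty$, then $M(Q_k)\to0$, and the uniform H\"older bound gives $\varepsilon_k\to0$. This proves \eqref{eq:resolution} for $q=\infty$. The other exponents follow by interpolation, since $\limsup_n\|r_{k,n}\|_{L^2}\le2M(u)^{1/2}$ by (i).
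\end{proof}

\subsection{Proof of Proposition \ref{propo:average}}
We use the following Liouville property, which is proved in Section \ref{Sec:liouville}.

\begin{propo}[Liouville property]\label{propo:liouville}
Let $f\in\cF_0$. Let $\nu$ be a positive Borel measure on $\cA_f\setminus\{0\}$, invariant under all the translations $\theta_{s,\bz}$, such that $\int U(0,0)^2d\nu(U)<\infty$. Then $\nu$-almost every $U$ is a solitary wave.
\end{propo}

\begin{proof}[Proof of Proposition \ref{propo:average}]
Assume that the conclusion fails. Then there exist $f_n\to f$, $R$-bounded solutions $u_n$ and times $T_n$ such that $\frac1n\int_{T_n}^{T_n+n}D_n>\varepsilon$. For each $n$, the time $T_n$ can be taken arbitrarily large, so we may assume that $T_n\to+\infty$ and that \eqref{eq:free_small} holds with $t_n=T_n$. On the locally compact space $\cX\setminus\{0\}$, we define measures $\nu_n$ by
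\[
\int\Phi\,d\nu_n:=\frac1n\int_{T_n}^{T_n+n}\int_{\R^3}\Phi(\theta_{t,\bz}v_n)\,d\bz\,dt .
\]
A compact subset of $\cX\setminus\{0\}$ is covered by finitely many sets $\{V:|V(t_i,\bx_i)|>\alpha\}$, with $\alpha>0$. By Chebyshev's inequality, for $\Phi\in C_c(\cX\setminus\{0\})$ the inner integral is therefore bounded uniformly in $t$ and $n$. Hence a subsequence of $\nu_n$ converges vaguely to a Radon measure $\nu$.

Each $\nu_n$ is invariant under space translations, and a time translation changes $\int\Phi\,d\nu_n$ by $O(1/n)$. So $\nu$ is invariant under all translations. It is carried by $\cA_f$, by Lemma \ref{lemm:limit}, and $\int U(0,0)^2d\nu\le4R^2$ by lower semicontinuity. By Proposition \ref{propo:liouville}, $\nu$ is carried by $\cT$.

Now let $\Phi(V):=(d(V,\cT)-\varepsilon/4)_+$. It belongs to $C_c(\cX\setminus\{0\})$ because $0\in\cT$, and $\int\Phi\,d\nu=0$. If $D_n(t)>\varepsilon/2$, the H\"older bound shows that $\Phi(\theta_{t,\bz}v_n)\ge\varepsilon/8$ for $\bz$ in a ball whose radius does not depend on $t$ and $n$. Such times fill a proportion at least $\varepsilon/2$ of $[T_n,T_n+n]$. Thus $\int\Phi\,d\nu_n$ is bounded below by a positive constant, a contradiction.
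\end{proof}

\section{The Liouville property}\label{Sec:liouville}

\subsection{Proof of Proposition \ref{propo:liouville}}
In this section, $f=0$ on $[-2\delta,2\delta]$. For $U\in\cA_f$ and $\bv=(v_1,v_2,v_3)\in\R^3$, we set
\[
\tilde U(t,\bx):=U(t,\bx+t\bv),\qquad F:=f(\tilde U),\qquad p(\lambda):=p_0(\lambda)-\bv\cdot\lambda .
\]
We say that $U$ \emph{has velocity} $\bv$ if, for every $\varepsilon>0$, there exists $C_\varepsilon>0$ such that
\begin{equation}\label{eq:velocity}
\supp F\subset\{(t,\bx):|\bx|\le C_\varepsilon+\varepsilon|t|\}.
\end{equation}
In that case $|\widehat F(s,\lambda)|\lesssim e^{|\re\lambda|(C_\varepsilon+\varepsilon|s|)}$. Hence the formulas
\begin{equation}\label{defi:G}
G(t,\lambda):=\begin{cases}\displaystyle\lambda_1\int_{-\infty}^te^{(t-s)p(\lambda)}\widehat F(s,\lambda)\,ds&\text{if }\re p(\lambda)<0,\\[8pt]
\displaystyle-\lambda_1\int_t^\infty e^{(t-s)p(\lambda)}\widehat F(s,\lambda)\,ds&\text{if }\re p(\lambda)>0,\end{cases}
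\end{equation}
define a holomorphic function of $\lambda$ on the dense open set $\{\re p\ne0\}$. It satisfies
\begin{equation}\label{eq:G_time}
G(t,\lambda)=e^{tp(\lambda)}G(0,\lambda)+\lambda_1\int_0^te^{(t-s)p(\lambda)}\widehat F(s,\lambda)\,ds,
\end{equation}
where the last term is entire. We need two results on $G$, whose proofs are postponed.

\begin{propo}[Analytic continuation]\label{propo:continuation}
Let $U\in\cA_f$ have velocity $\bv$. If $\bv=c\be_1$ with $c\ge0$, then $G(t,\cdot)$ extends holomorphically to $\C^3\setminus\{\lambda^2=c\}$. For any other $\bv$, it extends to $\C^3$. In both cases, the extension coincides with the Fourier transform of $\tilde U(t)$ almost everywhere on $i\R^3$.
\end{propo}

\begin{propo}[Rigidity]\label{propo:rigidity}
Let $U\in\cA_f$ have velocity $\bv$.
\begin{itemize}
\item[(i)] If $G(0,\cdot)$ is entire, then $U=0$.
\item[(ii)] If $\bv=c\be_1$ and $(\lambda^2-c)G(0,\lambda)$ is entire, then $\tilde U$ does not depend on $t$.
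\end{itemize}
\end{propo}

When $\bv=c\be_1$, we use on $\{\lambda_1\lambda_+\ne0\}$ the global coordinates
\[
q:=\lambda^2-c\in\C,\qquad w:=(\lambda_1,\lambda_+)\in(\C^*)^2 .
\]
Then $p=\lambda_1q$ and $\lambda_-=(q+c-\lambda_1^2)/\lambda_+$. Proposition \ref{propo:continuation} provides a Laurent expansion $G(0,\lambda)=\sum_{m\in\mathbb Z}G_m(w)q^m$ for $q\ne0$, with holomorphic coefficients. The set $\{\lambda^2=c,\ \lambda_1\lambda_+=0\}$ has codimension two and is therefore removable. Thus the hypothesis of Proposition \ref{propo:rigidity} (ii) holds as soon as
\begin{equation}\label{eq:simple_pole}
G_{-m}\equiv0\quad\text{for all } m\ge2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{propo:liouville}]
\emph{First step: a finite invariant measure.} By invariance, $\int U(t,\bx)^2d\nu<\infty$ for all $(t,\bx)$, so $\nu$ is $\sigma$-finite. Let $\mathcal I$ be the $\sigma$-algebra of Borel subsets of $\cA_f\setminus\{0\}$ which are invariant under space translations. Let $\mathbb P$ be the restriction to $\mathcal I$ of the finite measure $U(0,0)^2d\nu$. The mass $M(U)$ is positive and does not depend on time. Hence, for an $\mathcal I$-measurable $g\ge0$ and $t\in\R$,
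\begin{align*}
\int g\,U(t,0)^2d\nu&=\iint\frac g{M(U)}U(t,0)^2U(0,\bz)^2\,d\nu\,d\bz\\
&=\iint\frac g{M(U)}U(t,-\bz)^2U(0,0)^2\,d\nu\,d\bz=\int g\,d\mathbb P .
\end{align*}
For $t=-1$, the left-hand side equals $\int g\circ\theta_{1,0}\,d\mathbb P$. Thus the invertible map $\theta_{1,0}$ preserves $\mathbb P$.

\medskip
\noindent\emph{Second step: almost every solution has a velocity.} Let $U\in\cA_f\setminus\{0\}$. By \eqref{eq:two_duhamel}, the set $\{|U|\ge\delta\}$ is not empty. By Lemma \ref{lemm:step}, from any of its points we can move forward or backward within this set, with time steps in $[1/k,k]$ and space steps at most $k$. Consequently, for $\be\in\{\pm\be_1,\pm\be_2,\pm\be_3\}$ and $n\in\mathbb Z$, the quantity
\[
X_{\be}(n):=\max\{\be\cdot\bx:\ |U(s,\bx)|\ge\delta\text{ for some } s\in[n-k,n+k]\}
\]
is well defined, and $|X_\be(n+1)-X_\be(n)|\le k^2$. It is a Borel function of $U$, and $X_\be(1)-X_\be(0)$ is $\mathcal I$-measurable.

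Let $\mathcal G\in\mathcal I$ be the set of $U$ such that, for each $\be$, $X_\be(n)/n$ has the same limit $v_\be$ as $n\to+\infty$ and as $n\to-\infty$. It is invariant under $\theta_{1,0}$ and has full measure by Birkhoff's theorem. Since $X_\be+X_{-\be}\ge0$, the two limits give $v_\be+v_{-\be}\ge0$ and $v_\be+v_{-\be}\le0$. Therefore every $U\in\mathcal G$ has velocity $\bv=(v_{\be_1},v_{\be_2},v_{\be_3})$. As $U\neq0$, Propositions \ref{propo:continuation} and \ref{propo:rigidity} (i) show that $\bv=c\be_1$ with $c=c(U)\ge0$.

\medskip
\noindent\emph{Third step: the residue is constant in time.} Fix $w=(\lambda_1,\lambda_+)$ with $|\lambda_1\lambda_+|>2k^2$. For $U\in\mathcal G$, $\tau\in\C$ and any $r>0$, let
\[
a_U(\tau):=\frac1{2\pi i}\oint_{|q|=r}e^{\tau\lambda_1q}G(0,\lambda)\,dq=\sum_{m\ge0}\frac{(\tau\lambda_1)^m}{m!}G_{-m-1}(w).
\]
Since $r$ is arbitrary, $a_U$ is an entire function of exponential type zero. On the circle, $G$ is given by \eqref{defi:G} except at two points, so $a_U$ is a Borel function of $U$.

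Let $n\in\mathbb Z$, $\bz\in\R^3$ and $Z:=z_2+iz_3$. Replacing $U$ by $\theta_{n,\bz}U$ replaces $G(0,\lambda)$ by $e^{-\lambda\cdot(\bz-n\bv)}G(n,\lambda)$. Moreover $\lambda\cdot\bz=\lambda_1z_1+\frac12(\lambda_+\bar Z+\lambda_-Z)$ is the sum of $qZ/(2\lambda_+)$ and of a term independent of $q$. By \eqref{eq:G_time}, we obtain, for some constant $C\ne0$,
\begin{equation}\label{eq:covariance}
a_{\theta_{n,\bz}U}(\tau)=C\,a_U\Big(\tau+n-\frac Z{2\lambda_1\lambda_+}\Big).
\end{equation}
Define
\[
\tau_n:=n-\frac{X_{\be_2}(n)+iX_{\be_3}(n)}{2\lambda_1\lambda_+},\qquad\varrho(U):=\dist\big(\tau_0,a_U^{-1}(0)\big)\in[0,\infty].
\]
By \eqref{eq:covariance}, $\varrho(\theta_{n,\bz}U)=\dist(\tau_n,a_U^{-1}(0))$. In particular, $\varrho$ is $\mathcal I$-measurable. By the choice of $w$, we have $\frac12|n-n'|\le|\tau_n-\tau_{n'}|\le2|n-n'|$.

Let $b\ge1$ be an integer. By Birkhoff's theorem, for almost every $U$ in $\{\varrho\le b\}$, the integers $n\ge0$ such that $\varrho(\theta_{n,0}U)\le b$ have positive density. For such $U$, the number of zeros of $a_U$ in $\{|\tau|\le T\}$ grows at least linearly in $T$. By Jensen's formula, a nonzero function of exponential type zero has only $o(T)$ zeros there. Hence, almost everywhere, $a_U$ either vanishes identically or has no zero. In the second case, it is constant by Hadamard's factorization theorem.

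Thus, almost everywhere, $G_{-m}(w)=0$ for all $m\ge2$. Applying this to a countable dense set of admissible $w$, we get \eqref{eq:simple_pole} by analyticity. By Proposition \ref{propo:rigidity} (ii), the set $\mathcal N:=\cA_f\setminus\cT$ is $\mathbb P$-negligible. As $\mathcal N$ is translation-invariant, $\int_{\mathcal N}U(t,\bx)^2d\nu=0$ for all rational $(t,\bx)$. Therefore $\nu(\mathcal N)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{propo:continuation}}
The Fourier transform of $\tilde U(t)$ also satisfies \eqref{eq:G_time}, so it suffices to consider $G:=G(0,\cdot)$. Let $\Omega$ be the open set of points near which $G$ has a holomorphic extension. These extensions agree with each other, because $\{\re p\ne0\}$ is dense. We call $\lambda$ \emph{regular} if $\nabla p(\lambda)\ne0$. Since
\[
\nabla p=\left(3\lambda_1^2+\lambda_2^2+\lambda_3^2-v_1,\ 2\lambda_1\lambda_2-v_2,\ 2\lambda_1\lambda_3-v_3\right),
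\]
the other points form an algebraic set of dimension at most one.

\medskip
\noindent\emph{First step: the regular points of $i\R^3$ belong to $\Omega$.} Let $i\zeta_0$ be such a point. The vector $\bn:=\nabla p(i\zeta_0)$ is real. We work in a ball centered at $i\zeta_0$ where $|\nabla p-\bn|\le|\bn|/4$. Let $\Gamma:=\{\mu\in\R^3:\bn\cdot\mu>|\bn||\mu|/2\}$. As $\re p=0$ on $i\R^3$, we have in this ball
\[
\pm\re p(\mu+i\zeta)\ge|\bn||\mu|/4\quad\text{for }\mu\in\pm\Gamma .
\]
For $\chi\in C_c^\infty(\R^3)$ supported near $\zeta_0$ and small $\mu\in\Gamma$, we write
\[
\int\chi(\zeta)G(\mu+i\zeta)\,d\zeta=-\int_0^\infty\!\!\int F(s,\bx)H_\mu(s,\bx)\,d\bx\,ds,\qquad H_\mu:=\int\chi(\zeta)\lambda_1e^{\Psi}d\zeta,
\]
where $\lambda=\mu+i\zeta$ and $\Psi:=\lambda\cdot\bx-sp(\lambda)$. We use \eqref{eq:velocity} with $\varepsilon=|\bn|/4$. On the support of $F$, it gives
\[
\re\Psi\le C_\varepsilon|\mu|,\qquad|\bn\cdot\nabla_\zeta\Psi|\ge|\bn|\left(s|\bn|/2-C_\varepsilon\right),
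\]
while the higher derivatives of $\Psi$ in $\zeta$ are $O(s)$. Two integrations by parts yield $|H_\mu|\lesssim(1+s)^{-2}$ there, uniformly in $\mu$. Since $F\in L^\infty(\R:L^1)$, we may let $\mu\to0$ by dominated convergence. By the first formula in \eqref{eq:two_duhamel}, the limit is $\int\chi(\zeta)\widehat U(0,i\zeta)\,d\zeta$. The second formula gives the same limit for $\mu\in-\Gamma$.

We now apply the edge-of-the-wedge theorem \cite{Rud71}: if a function is holomorphic in two opposite local wedges and has the same distributional boundary value from both sides, then it extends holomorphically to a neighborhood of the edge. The extension agrees with $G$ on the wedges, and hence on both sides of the smooth hypersurface $\{\re p=0\}$ near $i\zeta_0$. Thus $i\zeta_0\in\Omega$, and $G=\widehat U(0,\cdot)$ on $i\R^3$ near $i\zeta_0$.

\medskip
\noindent\emph{Second step: propagation along the level sets of $p$.} Let $\tau\in\R$. We claim that a regular point $\lambda^0$ of $\{p=i\tau\}$ which is a limit of points of $\Omega\cap\{p=i\tau\}$ belongs to $\Omega$. The argument is that of Hartogs' lemma.

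Take holomorphic coordinates $(z,\omega)\in\C\times\C^2$ centered at $\lambda^0$, with $z=p-i\tau$. There exist $r>0$ and concentric balls $B_1\Subset B_2\Subset B_3$ in $\C^2$, with $0\in B_2$, such that $G$ is holomorphic near $\{|z|\le2r\}\times\bar B_1$ and near $\{|z|\le2r,\ \re z\ne0\}\times\bar B_3$. For $0<\sigma<r$, we expand $G=\sum_mg_m(\omega)(z-\sigma)^m$. By Cauchy's estimates, $|g_m|\le Cr^{-m}$ on $B_1$ and $|g_m|\le C_\sigma(\sigma/2)^{-m}$ on $B_3$. By the three circles theorem,
\[
|g_m|\le C'_\sigma\big(r^\vartheta(\sigma/2)^{1-\vartheta}\big)^{-m}\quad\text{on }B_2,
\]
where $\vartheta\in(0,1)$ depends only on the balls. For small $\sigma$, the series thus converges on $\{|z-\sigma|<2\sigma\}\times B_2$, which is a neighborhood of $\lambda^0$. Its sum equals $G$ when $\omega\in B_1$, and hence wherever $\re z\ne0$. This proves the claim.

The regular points of an irreducible component of $\{p=i\tau\}$ form a connected set. Therefore, if such a component contains a regular point of $i\R^3$, all its regular points belong to $\Omega$.

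\medskip
\noindent\emph{Third step: irreducibility.} If $|\eta|^2+v_1>0$, the function $\xi\mapsto ip(i\xi,i\eta)=\xi|\zeta|^2+\bv\cdot\zeta$ has a positive derivative and maps $\R$ onto $\R$. So each set $\{p=i\tau\}$ contains a regular point of $i\R^3$. With $v_+:=v_2+iv_3$, we have
\[
p-i\tau=\big(\lambda_1\lambda_+-\tfrac12v_+\big)\lambda_-+\big(\lambda_1^3-v_1\lambda_1-\tfrac12\bar v_+\lambda_+-i\tau\big).
\]
This polynomial has degree one in $\lambda_-$, so it is irreducible unless its two coefficients have a common factor. If $v_+\ne0$, they are irreducible and not proportional. If $v_+=0$, the only possible common factor is $\lambda_1$, and it occurs only for $\tau=0$.

It remains to consider the case $\bv=c\be_1$ and $\tau=0$, where $p=\lambda_1(\lambda^2-c)$. The plane $\{\lambda_1=0\}$ contains regular points of $i\R^3$. If $c<0$, so does the irreducible quadric $\{\lambda^2=c\}$, namely $i\sqrt{-c}\,\be_1$.

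Thus $\Omega$ contains all the regular points, except possibly those of the quadric when $\bv=c\be_1$ with $c\ge0$. Analytic sets of codimension two are removable, so the proof is complete. \qed

\subsection{Proof of Proposition \ref{propo:rigidity}}
In case (i), we set $W:=\tilde U$ and $h:=0$. In case (ii), we fix $h\in\R$ and set $W:=\tilde U(\cdot+h)-\tilde U$. We have to show that $W=0$. In both cases $W\in L^\infty(\R:L^2)$ and
\begin{equation}\label{eq:W}
\mathcal PW=-\partial_x(VW),\qquad\mathcal P:=\partial_t-\bv\cdot\nabla+\partial_x\Delta,
\end{equation}
for some function $V$ with $|V|\le KC_0$. The Fourier transform of $W(t)$ is the restriction of $G(t,\cdot)$, respectively of $G(t+h,\cdot)-G(t,\cdot)$. We denote this function by $\widehat W(t,\cdot)$. It is entire by \eqref{eq:G_time}, because in case (ii) $e^{hp}-1$ is divisible by $\lambda^2-c$.

\medskip
\noindent\emph{First step: $W(t)$ has compact support.} Fix $t\in\R$ and $\varepsilon\in(0,1]$, and let $\rho:=C_\varepsilon+\varepsilon|t|+|h|$. The functions $F(t+s)$ and $F(t+h+s)$ are supported in $\{|\bx|\le\rho+|s|\}$. By \eqref{defi:G},
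\[
|\widehat W(t,\lambda)|\lesssim\frac{|\lambda|e^{\rho|\lambda|}}{|\re p(\lambda)|}\quad\text{if }|\re p(\lambda)|\ge2|\re\lambda|>0 .
\]
Note that $\re p(N\lambda)=N^3\re p_0(\lambda)-N\bv\cdot\re\lambda$. Hence, for any $A\ge1$ and for $N$ large depending on $A$ and $\bv$,
\begin{equation}\label{eq:good}
|\widehat W(t,N\lambda)|\lesssim\frac{e^{A\rho N}}{|\re p_0(\lambda)|}\quad\text{if }|\lambda|\le A\text{ and }0<|\re\lambda|\le A|\re p_0(\lambda)| .
\end{equation}

We claim that $|\widehat W(t,N\lambda^0)|\lesssim e^{A\rho N}$, for an absolute constant $A$, whenever $|\lambda^0_1|=|\lambda^0_+|=1$ and $|p_0(\lambda^0)|=3$. If $|\re p_0(\lambda^0)|\ge1/4$, this follows from \eqref{eq:good}. Otherwise, $p_0(\lambda^0)=\mp i(3+\sigma_0)$ with $|\sigma_0|\le1/2$. We then define an analytic disc $\lambda(\sigma)$, $|\sigma|\le1$, by
\[
\lambda_1=\pm ie^{\alpha(1-\sigma^2)},\qquad\lambda_+=i\sqrt{2+\sigma}\,e^{\alpha'(1-\sigma^2)},\qquad p_0(\lambda)=\mp i(3+\sigma).
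\]
The last equation determines $\lambda_-$. We choose $\alpha,\alpha'\in\C$, bounded by an absolute constant, such that $\lambda(\sigma_0)=\lambda^0$. When $\sigma^2=1$, the point $\lambda(\sigma)=(\pm i,i\sqrt{2+\sigma},0)$ lies in $i\R^3$. Thus, on the unit circle,
\[
|\lambda(\sigma)|\le A,\qquad|\re\lambda(\sigma)|\le A|\im\sigma|=A|\re p_0(\lambda(\sigma))|
\]
for an absolute constant $A$. By \eqref{eq:good}, the subharmonic function $\log|\widehat W(t,N\lambda(\sigma))|$ is at most $A\rho N+C-\log|\im\sigma|$ on this circle. The last term is integrable, so Poisson's inequality at $\sigma_0$ proves the claim.

For $|\lambda_1|=|\lambda_+|=1$, the set $\{|p_0|\le3\}$ is a disc in the variable $\lambda_-$ which contains $\{|\lambda_-|\le1\}$. By the maximum principle, first in $\lambda_-$ and then on the polydisc, $|\widehat W(t,\lambda)|\lesssim e^{A\rho N}$ for $|\lambda_1|,|\lambda_+|,|\lambda_-|\le N$. Hence $\widehat W(t,\cdot)$ has exponential type at most $2A\rho$. It is square integrable on $i\R^3$, so the Paley-Wiener theorem gives, for every $\varepsilon\in(0,1]$,
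\begin{equation}\label{eq:suppW}
\supp W\subset\{|\bx|\le2A(C_\varepsilon+|h|+\varepsilon|t|)\}.
\end{equation}

\medskip
\noindent\emph{Second step: a Carleman estimate.} Let $\phi:=\iota_1x+\iota_2y_1-\gamma t$, with $\iota_1,\iota_2\in\{\pm1\}$ and $\gamma\in\R$. Let $g,g_0,g_1\in L^2(\R^4)$ have compact support in $\{|y_1|\le b\}$ and satisfy $\mathcal Pg=g_0+\partial_xg_1$. We claim that, for $N\ge1+|\bv|$,
\begin{equation}\label{eq:carleman}
\|e^{N\phi}g\|_{L^2}\le\frac{4b}N\left(\|e^{N\phi}g_0\|_{L^2}+\|e^{N\phi}g_1\|_{L^2}\right).
\end{equation}
Indeed, conjugate by $e^{N\phi}$ and take the Fourier transform in $(t,x,y_2)$. Then $\partial_x$ becomes a number $\kappa$ with $|\kappa|\ge N$, and $\mathcal P$ becomes $\kappa(\partial_{y_1}-r_1)(\partial_{y_1}-r_2)$, where $r_1+r_2=2N\iota_2+v_2/\kappa$. So one of the roots satisfies $|\re r_j|\ge N/2$. For $\psi\in H^1(\R)$ supported in $[-b,b]$ and $r\in\C$, Poincar\'e's inequality gives
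\[
\|\psi'-r\psi\|_{L^2}^2=\|\psi'-i(\im r)\psi\|_{L^2}^2+(\re r)^2\|\psi\|_{L^2}^2\ge\big((2b)^{-2}+(\re r)^2\big)\|\psi\|_{L^2}^2 .
\]
Applying this twice, dividing by $\kappa$ and using Plancherel's theorem, we obtain \eqref{eq:carleman}.

Let $\chi\in C_c^\infty(\R)$ be a function of $t$. By \eqref{eq:suppW}, $\chi W$ has compact support in some strip $\{|y_1|\le b\}$. We apply \eqref{eq:carleman} to $g=\chi W$, with $g_0=\chi'W$ and $g_1=-V\chi W$ by \eqref{eq:W}. This yields
\begin{equation}\label{eq:carleman_W}
\|e^{N\phi}\chi W\|_{L^2}\le\|e^{N\phi}\chi'W\|_{L^2}\quad\text{for }N\ge1+|\bv|+8b(1+KC_0).
\end{equation}

\medskip
\noindent\emph{Third step: conclusion.} Let $b_0>0$ be a bound for $|x|+|y_1|$ on $\supp W\cap\{|t|\le1\}$. Take $\gamma>0$, and $\chi$ equal to $1$ on $[0,T]$ and supported in $[-1,T+1]$. By \eqref{eq:suppW}, if $T$ is large, then $\phi\le b_0+\gamma$ on $\supp(\chi'W)$. Letting $N\to\infty$ in \eqref{eq:carleman_W}, we find that $\phi\le b_0+\gamma$ on $\supp(\chi W)$. We let $T\to\infty$ and then $\gamma\to0$, and we argue in the same way for negative times. Since the signs are arbitrary, we get $|x|+|y_1|\le b_0$ on the whole support of $W$.

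We may now use \eqref{eq:carleman_W} with $\gamma=0$, $b=b_0$, a fixed $N$ and the cutoff $\chi(t/T)$, where $\chi=1$ on $[-1,1]$. The weight is bounded above and below on $\supp W$. Therefore
\[
\int_{-T}^T\|W(t)\|_{L^2}^2\,dt\le\frac CT\sup_t\|W(t)\|_{L^2}^2,
\]
and letting $T\to\infty$ gives $W=0$. \qed

\section{The nonnegative case}\label{Sec:positive}

In this section, we prove Theorem \ref{theo:positive}. We assume that $f\ge0$, that $f=0$ on $[-2\delta,2\delta]$, and that $u$ is $R$-bounded.

\subsection{Motion of the source}

\begin{lemm}\label{lemm:chain}
There exist $\beta,t_0,C_1>0$ such that the solitary waves in $\cA_f$ have speed at least $\beta$ and the following holds. If $s,t\ge t_0$ and $|v(s,\bx)|\ge\delta$, then there exists $(t',\bx')$ with $|t'-t|\le C_1$, $|v(t',\bx')|\ge\delta$ and
\[
\operatorname{sgn}(s-t)\,\ell(\bx-\bx')\ge2\beta|s-t|-C_1\quad\text{for all }\ell\in\mathcal L .
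\]
\end{lemm}

\begin{proof}
A profile satisfies $(c+|\zeta|^2)\widehat Q=\widehat{f(Q)}$ and $\int f(Q)>0$. Since $|\zeta|^{-2}\notin L^2_{loc}(\R^3)$, its speed is positive. The set $\mathcal K:=\{U\in\cA_f\cap\cT:|U(0,0)|\ge\delta\}$ is compact and contains a translate of every solitary wave in $\cA_f$. Hence these speeds have a lower bound $c_->0$. We set $\beta:=c_-/8$.

Let $k$ be given by Lemma \ref{lemm:step}, $k':=k(1+KC_0)$ and $L:=\max(k,4k'/c_-)$. If $U\in\mathcal K$ has speed $c$, there is $\bx_0$ with $|\bx_0|\le k'$ and $|U(0,\bx_0)|>2\delta$. Then $|U(\pm L,\bx_0\pm cL\be_1)|>2\delta$, and $\pm\ell(\bx_0\pm cL\be_1)\ge4\beta L$ for all $\ell\in\mathcal L$.

By compactness and Lemmas \ref{lemm:limit} and \ref{lemm:step}, there are therefore $t_0,\varepsilon_0>0$ with the following property. From any point of $\{|v|\ge\delta\}$ at a time $s\ge t_0$, we can move within this set, in either time direction,
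\begin{itemize}
\item by a \emph{short step}, of duration in $[1/k,k]$ and length at most $k$;
\item if $D(s)\le\varepsilon_0$, by a \emph{long step} of duration $L$, which increases every $\ell\in\mathcal L$ by at least $4\beta L$ if it goes forward, and decreases it by at least $4\beta L$ if it goes backward.
\end{itemize}
We start from $(s,\bx)$ and move towards the time $t$, taking a long step whenever $D\le\varepsilon_0$ and a short step otherwise. We stop at distance at most $L$ from $t$. The short steps start at $1/k$-separated times where $D>\varepsilon_0$. By \eqref{eq:uniform} and the uniform continuity of $D$, their number is at most $\alpha|s-t|+C_\alpha$ for every $\alpha>0$. Taking $\alpha$ small proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{theo:positive} (i)}
Let $\mathcal B:=\{s\ge0:\|S(s)u_+\|_{L^\infty}>\delta\}$. For $s\in\mathcal B$, we have $\|\partial_xf(u(s))\|_{L^2}\le KR\|u(s)\|_{L^\infty}\le C\|S(s)u_+\|_{L^\infty}^4$. By Lemma \ref{lemm:linear} (ii),
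\begin{equation}\label{eq:bad}
\int_{\mathcal B}\|\partial_xf(u(s))\|_{L^2}\,ds<\infty .
\end{equation}
For $s\notin\mathcal B$, $\partial_xf(u(s))$ is bounded in $L^2$ and supported in $\{|v(s)|\ge\delta\}$. For $t\ge t_0$, consider the compact set
\[
\Sigma(t):=\{\bx:\ |v(t',\bx)|\ge\delta\text{ for some } t'\in[t-C_1,t+C_1]\}.
\]
If it is empty for some $t\ge t_0$, then $|v|<\delta$ after the time $t_0$, by Lemma \ref{lemm:chain}. In that case $v(t)\to0$ in $L^2$ by \eqref{eq:v} and \eqref{eq:bad}, and both parts of the theorem hold. We assume from now on that $\Sigma(t)$ is never empty, and we denote by $\ell^-(t)$ and $\ell^+(t)$ the minimum and the maximum of $\ell\in\mathcal L$ on it.

By Lemma \ref{lemm:chain}, $\ell\ge\ell^-(t)+2\beta(s-t)-C_1$ on $\{|v(s)|\ge\delta\}$ for $s\ge t$. In particular, $\ell^-(t)\ge2\beta t-C$. Let $a:=\sqrt{\beta/2}$. By Lemma \ref{lemm:linear} (iii), for $s\ge t$ and $s\notin\mathcal B$,
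\[
\big\|e^{-a(\ell-\ell^-(t))}S(t-s)\partial_xf(u(s))\big\|_{L^2}\le Ce^{-a\beta(s-t)} .
\]
Combining this with \eqref{eq:v} and \eqref{eq:bad}, we obtain
\begin{equation}\label{eq:left}
\|v(t)\|_{L^2(\ell<\ell^-(t)-r)}\le Ce^{-ar}+o(1)\quad\text{as }t\to+\infty,
\end{equation}
uniformly in $r\ge0$. The choice $\ell=x$ proves (i). \qed

\subsection{Proof of Theorem \ref{theo:positive} (ii)}
\emph{First step: localization.} For $t\ge t_1\ge t_0$, we write
\[
v(t)=S(t-t_1)v(t_1)-\int_{t_1}^tS(t-s)\partial_xf(u(s))\,ds .
\]
The first term tends to $0$ in $L^2(x>\beta t)$, by Lemma \ref{lemm:linear} (iii) with a small exponent and by density. In the integral, the contribution of $\mathcal B$ is small for large $t_1$. The other times are treated as above, with the weight $e^{a(x-x^+(t))}$. Hence
\begin{equation}\label{eq:right}
\|v(t)\|_{L^2(x>x^+(t)+r)}\le Ce^{-ar}+o(1).
\end{equation}

Every $U\in\cA_f\setminus\{0\}$ has mass at least $M_*$. Indeed, $U$ is an $R$-bounded solution with $U_+=0$, so its function $D$ tends to $0$ along a sequence $t_n\to+\infty$. By Lemma \ref{lemm:step}, we can choose $\bz_n$ so that $\theta_{t_n,\bz_n}U$ has a nonzero limit point, and this limit is a solitary wave.

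It follows that the diameter of $\Sigma(t)$ stays bounded as $t\to+\infty$. Otherwise, we would find two nonzero limit objects along sequences of points moving away from each other, and \eqref{eq:v_bounds} would give $M(u)-M(u_+)\ge2M_*$. Choose $\bz(t)\in\Sigma(t)$. By \eqref{eq:left} and \eqref{eq:right},
\[
\|v(t)\|_{L^2(|\bx-\bz(t)|>r)}\le Ce^{-ar/3}+o(1).
\]
Let $t_n\to+\infty$ be any sequence. Up to a subsequence, $\theta_{t_n,\bz(t_n)}v\to U\in\cA_f\setminus\{0\}$, and the convergence at time $0$ holds in $L^2$. It suffices to prove that $U$ is a solitary wave. For each $t$, the sequence $\bz(t_n+t)-\bz(t_n)$ is bounded, since $U(t)\ne0$. So there is a point $\mathbf Z(t)$ such that
\begin{equation}\label{eq:U_loc}
\|U(t)\|_{L^2(|\bx-\mathbf Z(t)|>r)}\le Ce^{-ar/3}\quad\text{for all } r\ge0 .
\end{equation}
The function $\mathbf Z$ is locally bounded, because $U\in C(\R:L^2)$ by conservation of mass. By the H\"older bound, $f(U(t))$ is supported at bounded distance from $\mathbf Z(t)$.

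\medskip
\noindent\emph{Second step: $U$ has a velocity.} By \eqref{eq:U_loc}, we may test the equation against $e^{i\eta\cdot\by}$, $\by$ and $x$. Thus $\widehat U(t,(0,i\eta))$ and $\int\by U$ are conserved, and $\frac d{dt}\int xU=\int f(U)$.

We apply \eqref{eq:uniform} to $U$ and to $U(-t,-\bx)$. As $|t|\to\infty$ outside a set of density zero, every limit point of $U(t,\cdot+\mathbf Z(t))$ is a profile $Q$, of some speed $c$, and the convergence holds in $L^1\cap L^2$. Since $c\int Q=\int f(Q)>0$, we have $\int U>0$. The conservation of $\int\by U$ now shows that the last two components of $\mathbf Z$ are bounded, and we may take them equal to $0$. Then, for $\sigma\in i\R$,
\[
\widehat U(0,\sigma\be_2)=\frac{\widehat{f(Q)}(\sigma\be_2)}{c-\sigma^2}.
\]
The numerator is entire in $\sigma$ and positive on $\R$. So the poles of the meromorphic extension of the left-hand side are exactly $\pm\sqrt c$, and $c$ is the same for all limit points. Therefore $\int f(U(t))\to c\int U$ as $|t|\to\infty$ outside a set of density zero. This gives $\int xU(t)=ct\int U+o(|t|)$, so that $\mathbf Z(t)=ct\be_1+o(|t|)$. Hence $U$ has velocity $c\be_1$.

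\medskip
\noindent\emph{Third step: the pole is simple.} Fix $w=(\lambda_1,\lambda_+)\in(\C^*)^2$ with $\lambda_1\in i\R$. Since $F$ is supported in $\{|\by|\le C\}$, $\widehat F(s,\lambda)$ is bounded for $s\in\R$ and $|q|\le1$. By \eqref{defi:G}, $|G(0,\lambda)|\le C/|\im q|$. On the circle $|q|=r\le1$, we have $|q^2-r^2|=2r|\im q|$, and so
\[
G_{-m}(w)-r^2G_{2-m}(w)=\frac1{2\pi i}\oint_{|q|=r}G(0,\lambda)\,q^{m-3}(q^2-r^2)\,dq=O(r^{m-1}).
\]
Letting $r\to0$, we get $G_{-m}(w)=0$ for $m\ge2$. By analyticity in $\lambda_1$, \eqref{eq:simple_pole} holds. Proposition \ref{propo:rigidity} (ii) shows that $U$ is a solitary wave. \qed

\appendix

\section{Proof of Lemma \ref{lemm:linear}}\label{app:linear}

(i) For fixed $\xi$, $S(t)$ is a Schr\"odinger group in $\by\in\R^2$. Thus, after restriction to $\varepsilon<|\xi|<1/\varepsilon$, the kernel of $\partial_xS(t)$ is a constant multiple of
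\[
\frac1t\int_{\varepsilon<|\xi|<1/\varepsilon}e^{i\varphi(\xi)}d\xi,\qquad\varphi(\xi):=x\xi+t\xi^3-\frac{|\by|^2}{4t\xi}.
\]
We have $\varphi'''=6t+\frac{3|\by|^2}{2t\xi^4}$, so $|\varphi'''|\ge6|t|$. By van der Corput's lemma, the integral is $O(|t|^{-1/3})$, uniformly in $\varepsilon$ and $\bx$. It remains to let $\varepsilon\to0$.

(ii) If $g$ is the $x$-derivative of a Schwartz function, then $\|S(t)g\|_{L^3}\to0$ by (i) and interpolation with $L^2$. Such functions are dense in $H^1$, which gives the first assertion. Next, let $\chi\in C_c^\infty(\R^3)$. The Schr\"odinger dispersive estimate in $\by$ shows that the kernel of $\chi(D)S(t)$ is bounded by
\[
C\int_{|\xi|\le C}\min\big(1,|t\xi|^{-1}\big)\,d\xi\lesssim\frac{\log(2+|t|)}{1+|t|},
\]
which belongs to $L^2(\R)$. By the $TT^*$ argument and Young's inequality, $\chi(D)S(t)$ maps $L^2$ into $L^4(\R:L^\infty)$. By scaling, $\|P_NS(t)g\|_{L^4(\R:L^\infty)}\lesssim N^{3/4}\|P_Ng\|_{L^2}$, and this is summable for $g\in H^1$.

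(iii) For $\ell=x+by_j$ with $b\in\{0,\pm1\}$, we compute
\[
\re p_0(a\nabla\ell+i\zeta)=(1+b^2)a^3-a\left(3\xi^2+|\eta|^2+2b\,\xi\eta_j\right).
\]
The quadratic form is nonnegative. Hence $|e^{tp_0(a'\nabla\ell+i\zeta)}|\le e^{2a^3t}$ for all $a'$ between $0$ and $a$. The estimate follows by shifting the contour and using Plancherel's theorem. \qed

\end{document}
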